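\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\lis}{\mathsf{LIS}}
\newcommand{\lcs}{\mathsf{LCS}}
\newcommand{\ed}{\mathsf{ED}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Query}{\textnormal{\textbf{Query}}}
\newcommand{\Solve}{\textnormal{\textbf{Solve}}}
\newcommand{\Mark}{\textnormal{\textbf{Mark}}}

\title{Space Efficient Exact Computation of String Measures}
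\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that edit distance (ED), longest common subsequence (LCS) and longest increasing subsequence (LIS) can be computed \emph{exactly} by deterministic algorithms that run simultaneously in polynomial time and polylogarithmic space. For every constant $\eps>0$ our algorithms use $O(\log^{2+\eps}n)$ bits, and they also output an optimal alignment or subsequence. Thus all three problems are in Steve's class $\mathsf{SC}$.

Cheng, Jin, Li and Zheng obtained $1\pm o(1)$ approximations in polynomial time with $O(\log^4n/\log\log n)$ bits, and left the exact case open even for strongly sublinear space. The best exact polynomial time algorithms so far used $n^{1-o(1)}$ bits for ED and LCS, and $n^{1/2-o(1)}$ bits for LIS.

All our results follow from one algorithm, which evaluates an entry of a min-plus product of Monge matrices. It also places reachability in layered planar digraphs in $\mathsf{SC}$.
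\end{abstract}

\section{Introduction}

This paper concerns the memory needed to evaluate three basic measures on strings in polynomial time.
\begin{description}
\item[Edit distance (ED):] the least number of single-symbol insertions, deletions and substitutions that turn one given string into another.
\item[Longest common subsequence (LCS):] the greatest length of a string that is a subsequence of both given strings.
\item[Longest increasing subsequence (LIS):] the greatest length of a strictly increasing subsequence of a string over an ordered alphabet.
\end{description}

On strings of length $n$, dynamic programming solves each problem in $O(n^2)$ time with $O(n)$ words of memory, and Hirschberg \cite{Hir75} showed how to recover an optimal solution within the same bounds. For ED and LCS the quadratic running time is essentially optimal under the strong exponential time hypothesis \cite{BI15,ABW15}. Much recent work has therefore gone into fast approximation; see for example \cite{MR26,Ope26}.

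Space is less well understood. Savitch's theorem \cite{Sav70} solves all three problems with $O(\log^2n)$ bits, but in $n^{O(\log n)}$ time. Cheng, Jin, Li and Zheng \cite{CJLZ20} (see also \cite{CFH21}) showed that polynomial time is possible if one settles for approximation. They obtain a factor $1\pm O(1/\log\log n)$ with $O(\log^4n/\log\log n)$ bits. Their last open problem asks whether some hardness result explains the absence of exact polynomial time algorithms for ED and LCS in strongly sublinear space.

Exact algorithms have since improved only by factors $n^{o(1)}$. Kiyomi, Horiyama and Otachi \cite{KHO21} compute LCS and ED in $O(n^3)$ time with $O(n\log^{1.5}n/2^{\sqrt{\log n}})$ bits, and ask for $O(n^{1-\eps})$ bits. Chmel et al.\ \cite{CDK26} obtain space $n/2^{\Omega(\sqrt{\log n})}$ with all but $O(\log n)$ bits catalytic. For LIS, Kiyomi et al.\ \cite{KOO20} use $O(\sqrt n\log n)$ bits, which Matsumoto and Kiyomi \cite{MK26} recently lowered to $\sqrt n/2^{\Omega(\sqrt{\log n})}$.

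These questions are special cases of the question whether $\mathsf{NL}$ is contained in $\mathsf{SC}$, the class of problems solvable in polynomial time and polylogarithmic space at once. For general directed reachability the best polynomial time algorithm uses $n/2^{\Theta(\sqrt{\log n})}$ bits \cite{BBRS98}. For reachability in layered planar digraphs, Chakraborty and Tewari \cite{CT17} achieve $O(n^\eps)$ bits for every constant $\eps>0$. Their algorithm does not compute distances.

We show that approximation is unnecessary, and that the space can be brought within a factor $\log^\eps n$ of Savitch's bound. In the following theorems, $\eps\in(0,1]$ is an arbitrary constant.

\begin{theorem}\label{thm:ed}
Given strings $x,y$ of length at most $n$, a deterministic algorithm computes $\ed(x,y)$ exactly, and outputs an optimal alignment, with $O(\log^{2+\eps}n)$ bits of space in $n^{O(1/\eps^2)}$ time.
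\end{theorem}

\begin{theorem}\label{thm:lcs}
Given strings $x,y$ of length at most $n$, a deterministic algorithm computes $\lcs(x,y)$ exactly, and outputs a longest common subsequence, with $O(\log^{2+\eps}n)$ bits of space in $n^{O(1/\eps^2)}$ time.
\end{theorem}

\begin{theorem}\label{thm:lis}
Given a string $x$ of length $n$, a deterministic algorithm computes $\lis(x)$ exactly, and outputs a longest increasing subsequence, with $O(\log^{2+\eps}n)$ bits of space in $n^{O(1/\eps^2)}$ time.
\end{theorem}

Compared with the polylogarithmic space algorithms of \cite{CJLZ20}, these results remove the error and also use less space. They answer the question of \cite{KHO21}, and they rule out the kind of hardness asked about in \cite{CJLZ20}.

\begin{corollary}
The exact decision versions of ED, LCS and LIS are in $\mathsf{SC}$.
\end{corollary}

The only property of strings that we use is that the distance matrices of the dynamic programming grid are Monge. The general statement is as follows; definitions are in Section~\ref{sec:prelim}.

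\begin{theorem}\label{thm:monge}
Let $M_1,\dots,M_\ell$ be $w\times w$ Monge matrices with entries in $\{0,\dots,N\}$, where $\ell,w\le N$. Given oracle access to their entries, a deterministic algorithm computes any specified entry of the min-plus product of $M_1,\dots,M_\ell$ with $O(\log^{2+\eps}N)$ bits of space in $N^{O(1/\eps^2)}$ time.
\end{theorem}

In Section~\ref{sec:strings} we deduce the same space bound, in polynomial time, for layered planar reachability, which improves on \cite{CT17}. We also deduce it for weighted edit distance, dynamic time warping and discrete Fr\'echet distance.

\begin{remark}
The degree of our polynomial is large, and we have not optimized it. Our results do not replace the faster approximation algorithms of \cite{CJLZ20} that use $n^\delta$ space, or their streaming algorithms.
\end{remark}

\subsection{Technical Overview}

We want a shortest path that crosses a grid from left to right. Let $k$ be a small power of $\log n$. We can afford a recursion of depth $O(\log_kn)$ in which every call makes polylogarithmically many further calls.

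\subsubsection{Corridors}
Cut the grid into $k$ vertical strips and mark a few points on each dividing column. Find shortest paths from the source to the marks, one column after another. A shortest path to a new mark need not cross the paths already found. So its position in one column determines between which two marks it passes in every later column. Although there are exponentially many sequences of intervals between marks, only a few must be examined. We call these \emph{corridors}. Each corridor is a narrower instance of the same problem.

With evenly spaced marks, $O(\log_kn)$ rounds narrow the instance to single points, at polynomial total cost. The difficulty is that distances across a strip must also be computed recursively. A corridor is stored only at the dividing columns, so a call on a strip starts again at full width. Each of the $\log_kn$ levels of strips then costs a polynomial factor.

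\subsubsection{Hulls and Loads}
We let each call rediscover its own corridor. It computes additive approximations with errors $e=\Delta,\Delta/2,\dots$, and after each one restricts itself to the \emph{hull} spanned by the nearly optimal paths. A call is expensive if its hulls are wide. The slack in the Monge inequality, which we call \emph{stiffness}, limits how often this can happen: two pairs of endpoints separated by stiffness more than $8e$ have hulls that do not overlap at error $e$.

We turn this into a potential called the \emph{load}. Loads add up, to within a constant factor, over stiff pieces of a strip. The load of a strip exceeds that of its substrips by at most a polylogarithmic factor, so the load of the whole grid is polynomial.

\subsubsection{Budgets}
The algorithm never computes a load. Instead, each call has a budget $D$ that limits its recursion depth. It either succeeds, or fails with evidence that its total load is at least $k^D$. When a call on a corridor fails, we bisect the interval responsible and try again. If many disjoint stiff intervals are blamed, their loads add up and the caller has evidence for failing too.

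Bisection need not help on an interval with little stiffness. But any path through such an interval can be rerouted along a path we already know, at a small loss. Corridors therefore need to contain only stiff intervals, apart from their first and last strips. We subdivide those two strips, which lowers their load.

Subdivision makes instances longer, so we occasionally merge adjacent strips. We also retain only the innermost blamed intervals. A stack frame then has $O(k^5)$ words, which gives the exponent $2+\eps$.

\paragraph{Sources of the ideas.}
The Monge structure of alignment grids and the uncrossing of shortest paths are classical \cite{AKM87,AALM90}. Stiffness is the sum of the entries of the density matrix, or core, of a Monge matrix in a rectangle; see \cite{GGK24}. Cutting planar graphs along paths is familiar from Thorup's distance oracles \cite{Tho04}, and refining approximations to an exact answer is the scaling method \cite{Gab85}. Recursion on blocks with approximate answers is the approach of \cite{CJLZ20}. The closest precursor of our corridors is the crossing argument of \cite{CT17}, whose recursion loses a polynomial factor at each level. The load, and the budgeted recursion that avoids this loss, appear to be new.

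\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:tools} develops hulls and loads. Section~\ref{sec:alg} gives the algorithm and proves Theorem~\ref{thm:monge}. Section~\ref{sec:strings} derives the results on strings, and Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

The input is read-only, the output is write-only, and space is measured in bits of working memory. A word has $O(\log n)$ bits, and each input symbol fits in a word. Logarithms are to base $2$, and $[w]=\{1,\dots,w\}$. An \emph{interval} is a nonempty set of consecutive integers. A \emph{rectangle} is a product of two intervals in $[w]$.

\paragraph{Monge matrices.}
For a $w\times w$ integer matrix $d$, the \emph{stiffness} of a rectangle is
\[
\sigma_d([x,x']\times[y,y'])=d(x,y')+d(x',y)-d(x,y)-d(x',y').
\]
The matrix is \emph{Monge} if every rectangle has nonnegative stiffness. We write $X\times Y\preceq X'\times Y'$ if $\max X\le\min X'$ and $\max Y\le\min Y'$. A \emph{staircase} is a finite sequence of rectangles $R_1\preceq R_2\preceq\cdots$.

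\paragraph{Routes.}
Given Monge matrices $d_1,\dots,d_r$, a \emph{route} is a sequence $P=(P_0,\dots,P_r)$ of points of $[w]$. We say that $P_t$ lies in \emph{column} $t$. The cost of $P$ is $\cost(P)=\sum_t d_t(P_{t-1},P_t)$. The $(x,y)$ entry of the \emph{min-plus product} is the least cost of a route from $x$ to $y$.

We write $P\wedge Q$ and $P\vee Q$ for the coordinatewise minimum and maximum. Exchanging the parts of $P$ and $Q$ in columns $j,\dots,r$ changes their total cost by
\[
\sw_j(P,Q)=d_j(P_{j-1},Q_j)+d_j(Q_{j-1},P_j)-d_j(P_{j-1},P_j)-d_j(Q_{j-1},Q_j).
\]
The following facts are standard. A proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:monge}
For Monge matrices the following hold.
\begin{enumerate}
\item If $R_1,R_2,\dots$ is a staircase inside $R$, then $\sum_s\sigma_d(R_s)\le\sigma_d(R)$. In particular, stiffness is monotone under inclusion.
\item If $(P_{j-1}-Q_{j-1})(P_j-Q_j)\le0$, then $\sw_j(P,Q)\le0$. Otherwise $\sw_j(P,Q)$ is the stiffness, in $d_j$, of the rectangle with corners $(P_{j-1},P_j)$ and $(Q_{j-1},Q_j)$.
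\item $\cost(P\wedge Q)+\cost(P\vee Q)\le\cost(P)+\cost(Q)$.
\item For any intervals $Z_1,\dots,Z_{r-1}$, the least cost of a route from $x$ to $y$ with $P_t\in Z_t$ for $0<t<r$ is a Monge matrix in $(x,y)$.
\end{enumerate}
\end{lemma}

\section{Some Tools for Monge Products}\label{sec:tools}

Fix an input to Theorem~\ref{thm:monge}, and call the indices $1,\dots,\ell$ \emph{layers}. Let $\Delta$ be the least power of two that is at least $N^2$. The set of \emph{precisions} is $\cE=\{1,2,4,\dots,\Delta\}$, and $\Lambda=|\cE|=O(\log N)$.

\subsection{Slabs and Hulls}

\begin{definition}
A \emph{slab} $S$ covers an interval of layers and has a matrix $d_S$. It is of one of two kinds.
\begin{itemize}
\item A \emph{leaf} covers one layer $c$, and $d_S=M_c$.
\item A \emph{composite} slab is given by $q\ge2$ \emph{children} $S_1,\dots,S_q$, which are slabs covering consecutive intervals of layers, and by intervals $Z_1,\dots,Z_{q-1}\subseteq[w]$. An \emph{$S$-route} is a route $P$ for $d_{S_1},\dots,d_{S_q}$ with $P_i\in Z_i$ for $0<i<q$. The entry $d_S(x,y)$ is the least cost of an $S$-route from $x$ to $y$.
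\end{itemize}
\end{definition}

Every $d_S$ is Monge by Lemma~\ref{lem:monge}, and we write $\sigma_S$ for its stiffness. Every $S$-route costs at most $\ell N\le\Delta$. The \emph{excess} of an $S$-route $P$ is $\cost(P)-d_S(P_0,P_q)$.

Let $S$ be composite, $R$ a rectangle and $e\in\cE$. For $0\le i\le q$, let $H_i(R,e)$ be the smallest interval containing $P_i$ for all $S$-routes $P$ with $(P_0,P_q)\in R$ and excess at most $4e$. When a child $S_i$ is understood, we write
\[
R^e=H_{i-1}(R,e)\times H_i(R,e),\qquad R^*=Z_{i-1}\times Z_i,
\]
where $Z_0$ and $Z_q$ are defined by $Z_0\times Z_q=R$. We call $R^e$ the \emph{hull} of $R$ in $S_i$. It is monotone in $R$, and $R^e\subseteq R^*$.

\begin{lemma}\label{lem:hull}
Let $S_i$ be a child of $S$ and let $e\in\cE$.
\begin{enumerate}
\item $\sigma_{S_i}(R^e)\ge\sigma_S(R)$ for every rectangle $R$.
\item If $R_1\preceq R_2\preceq R_3$ and $\sigma_S(R_2)>8e$, then $R_1^e\preceq R_3^e$.
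\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:hull}]
Let $R=[x,x']\times[y,y']$. Take optimal $S$-routes $P$ from $x$ to $y$ and $Q$ from $x'$ to $y'$. Replacing them by $P\wedge Q$ and $P\vee Q$, we may assume $P\le Q$. Exchanging them at step $i$ gives $S$-routes from $x$ to $y'$ and from $x'$ to $y$. Hence
\[
\sigma_S(R)\le\sw_i(P,Q)=\sigma_{S_i}([P_{i-1},Q_{i-1}]\times[P_i,Q_i])\le\sigma_{S_i}(R^e).
\]

For the second part, let $P$ and $Q$ have excess at most $4e$ and endpoint pairs in $R_1$ and $R_3$ respectively. It suffices to show $P\le Q$. Otherwise, let $j\ge1$ be the first index with $P_j>Q_j$. Then $\sw_j(P,Q)\le0$, and exchanging the routes at step $j$ shows that $\sigma_S([P_0,Q_0]\times[P_q,Q_q])\le8e$. This rectangle contains $R_2$, a contradiction.
\end{proof}

\subsection{Loads}

Let $\Gamma\ge1$ be a parameter, to be fixed in Section~\ref{sec:alg}. The following quantities are used only in the analysis.

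\begin{definition}
For a slab $S$, a layer $c$ of $S$, a rectangle $R$ and $E\in\cE$, define the \emph{mass} $\mu_c(S,R)$ and the \emph{load} $\lambda_c(S,R,E)$ recursively. For a leaf,
\[
\mu_c(S,R)=\sigma_S(R),\qquad\lambda_c(S,R,E)=1+\sigma_S(R)/E.
\]
For a composite slab, let $S'$ be the child containing $c$, and put $f_e(R)=\Gamma\lambda_c(S',R^e,e)$. Then
\begin{align*}
\mu_c(S,R)&=\sum_{e\in\cE}\ \max_{(R_s)}\ \sum_s\min\{e,\sigma_S(R_s)\}\,f_e(R_s),\\
\lambda_c(S,R,E)&=\frac{\mu_c(S,R)}{E}+\sum_{e\in\cE}\min\{1,e/E\}\,f_e(R),
\end{align*}
where the maximum is over staircases $(R_s)$ inside $R$.
\end{definition}

The maximum exists because a rectangle of positive stiffness cannot occur twice in a staircase.

\begin{lemma}\label{lem:load}
Loads are at least $1$, and both masses and loads are monotone in $R$. For all $e,E\in\cE$:
\begin{enumerate}
\item[(a)] $\lambda_c(S,R,e)\le\max\{1,E/e\}\,\lambda_c(S,R,E)$.
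\item[(b)] $\min\{E,\sigma_S(R)\}\,\lambda_c(S,R,E)\le2\mu_c(S,R)\le2E\lambda_c(S,R,E)$.
\item[(c)] If $(R_s)$ is a staircase inside $R$, then $\sum_s\mu_c(S,R_s)\le\mu_c(S,R)$. If moreover $\sigma_S(R_s)\ge e$ for all $s$, then
$\sum_s\lambda_c(S,R_s,e)\le2(E/e)\,\lambda_c(S,R,E)$.
\item[(d)] If $S'$ is the child of $S$ containing $c$, then $\Gamma\lambda_c(S',R^e,e)\le\max\{1,E/e\}\,\lambda_c(S,R,E)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:load}]
The first sentence follows by induction on the slab. By inspection, $\lambda_c(S,R,E)$ is nonincreasing in $E$ and $E\lambda_c(S,R,E)$ is nondecreasing in $E$. This gives (a). Part (d) and the second inequality in (b) are immediate from the definition.

Write $\sigma=\sigma_S(R)$. The first inequality in (b) is clear for a leaf. For a composite slab, use $\min\{E,\sigma\}\min\{1,e/E\}\le\min\{e,\sigma\}$ to bound its left side by
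\[
\mu_c(S,R)+\sum_{e\in\cE}\min\{e,\sigma\}f_e(R).
\]
The sum is at most $\mu_c(S,R)$, since $R$ alone is a staircase.

For a leaf, the first statement in (c) is Lemma~\ref{lem:monge}(1). For a composite slab it holds because staircases inside the $R_s$ concatenate to a staircase inside $R$. If $\sigma_S(R_s)\ge e$, then (b) gives $\lambda_c(S,R_s,e)\le2\mu_c(S,R_s)/e$. Summing, and applying (b) again, proves the second statement.
\end{proof}

Part (d) says that passing to a hull in a child lowers the load. The next lemma is a converse, and it is the reason that the running time is polynomial.

\begin{lemma}\label{lem:key}
If $S'$ is the child of $S$ containing $c$, then
$\lambda_c(S,R,E)\le41\Lambda\Gamma\cdot\lambda_c(S',R^*,E)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We first bound the mass. Fix $e\in\cE$ and a staircase $(R_s)$ inside $R$, and put $a_s=\min\{e,\sigma_S(R_s)\}$. Divide the staircase into consecutive groups, closing a group as soon as its numbers $a_s$ sum to at least $9e$. Let $A_g$ be this sum for group $g$, and let $T_g$ be the smallest rectangle containing the group.

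The rectangles $T_g$ form a staircase inside $R$. We have $A_g\le10e$ and $A_g\le\sigma_S(T_g)$. By Lemma~\ref{lem:hull}(1), it follows that $A_g\le10\min\{e,\sigma_{S'}(T_g^e)\}$. Monotonicity and Lemma~\ref{lem:load}(b) now give
\[
\sum_{s\text{ in group }g}a_sf_e(R_s)\le A_g\,\Gamma\lambda_c(S',T_g^e,e)\le20\Gamma\mu_c(S',T_g^e).
\]
Every group except possibly the last has $\sigma_S(T_g)\ge9e$. By Lemma~\ref{lem:hull}(2), the hulls $T_g^e$ with $g$ odd form a staircase inside $R^*$, and so do those with $g$ even. Lemma~\ref{lem:load}(c) therefore gives $\sum_sa_sf_e(R_s)\le40\Gamma\mu_c(S',R^*)$. Summing over $e$,
\[
\mu_c(S,R)/E\le40\Lambda\Gamma\mu_c(S',R^*)/E\le40\Lambda\Gamma\lambda_c(S',R^*,E).
\]
Each of the other $\Lambda$ terms in the load satisfies
\[
\min\{1,e/E\}f_e(R)\le\Gamma\min\{1,e/E\}\lambda_c(S',R^*,e)\le\Gamma\lambda_c(S',R^*,E),
\]
by Lemma~\ref{lem:load}(a). This proves the lemma.
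\end{proof}

\section{Space Efficient Algorithm for Monge Products}\label{sec:alg}

The algorithm consists of two mutually recursive procedures. $\Query$ approximates an entry of a slab. $\Solve$ approximates a shortest route through a short sequence of slabs.

\subsection{Parameters and Conventions}

Let $k$ and $b$ be the least powers of two with $k\ge\log^{\eps/5}N$ and $b\ge6+10/\eps$. Put
\[
h=16bk,\qquad K_1=32h,\qquad m=8K_1hk,\qquad K_2=2^{\lceil\log(2hm\Lambda)\rceil},\qquad\Gamma=kK_2.
\]
For fixed $\eps$ we have $\Lambda\Gamma=O(k^5\Lambda^2)=O(k^{b-1})$. By increasing $N$ to a sufficiently large constant if necessary, we may assume $k\ge2$ and
\begin{equation}\label{eq:b}
k^b\ge82\Lambda\Gamma.
\end{equation}
All slabs used by the algorithm have at most $k$ children.

For a precision $E$, write $\bar E=E-1$. This is the additive error allowed at precision $E$, so precision $1$ means exact computation. Put $E_1=\max\{1,E/K_1\}$ and $E_2=\max\{1,E/K_2\}$. Then
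\begin{equation}\label{eq:prec}
E_2\le E_1\le E,\qquad K_1\bar E_1\le\bar E,\qquad K_2\bar E_2\le\bar E.
\end{equation}

\paragraph{Instances.}
An \emph{instance} $\cI$ consists of slabs $S_1,\dots,S_r$ covering consecutive intervals of layers, where $2\le r\le h+2k$, and intervals
\[
X_0=\{u\},\ X_1,\ \dots,\ X_{r-1},\ X_r=\{v\}.
\]
Write $d_t=d_{S_t}$ and $R_t=X_{t-1}\times X_t$. A route of the instance must satisfy $P_t\in X_t$ in each column. Let $F_t(y)$ be the least cost of such a route from $u$ to the point $y$ of column $t$.

A \emph{labelled route} is a route together with an integer label $g_t\ge d_t(P_{t-1},P_t)$ for each of its steps. Its \emph{value} is the sum of its labels. If it runs from $u$ to the point $y$ of column $t$, its \emph{error} is its value minus $F_t(y)$.

\paragraph{Failure.}
Each call has an integer \emph{budget} $D\ge0$ and is allowed to fail. With a failure we associate a \emph{$D$-certificate}. This is a nonnegative function $\nu$ on the layers of the call whose sum is at least $3k^D$. We write $\nu(J)$ for its sum over a set or slab of layers $J$, and $\nu|_S$ for its restriction to $S$, extended by zero.

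Certificates are too large to store. Instead, each call takes an extra argument $J$, called its \emph{probe}, which is an interval of layers or the empty set. On failure it returns only the number $\nu(J)$. The probe affects nothing else in the call. Since the procedures are deterministic, a caller can learn further sums of the same certificate by repeating the call with other probes.

Below, every certificate is either identically $1$ or a sum of scaled restrictions of certificates of failed subcalls. Its sum over $J$ is therefore obtained by probing those subcalls. We omit probes from the pseudocode.

\subsection{Approximating an Entry of a Slab}

Algorithm~\ref{alg:query} describes $\Query$. If any of its calls to $\Solve$ fails, then $\Query$ fails with the same certificate.

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{A slab $S$, points $x,y$, a precision $E$ and a budget $D$}
\lIf{$S$ is a leaf}{\Return the route $(x,y)$ with label $d_S(x,y)$}
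let $\cI$ consist of the children of $S$, with $X_0=\{x\}$, $X_q=\{y\}$ and $X_i=Z_i$ for $0<i<q$\;
\For{$e=\Delta,\Delta/2,\dots,E$}{
 $P\gets\Solve(\cI,e,D)$\;
 \lIf{$e=E$}{\Return $P$}
 \For{$i=1$ \KwTo $q-1$}{
  call an interval $X'\subseteq X_i$ \emph{accepted} if $\Solve$, run with parameters $e,D$ on $\cI$ with $X_i$ replaced by $X'$, returns a value at most $\val(P)+\bar e$\;
  find $\alpha_i\in X_i$ such that $[\min X_i,\alpha_i]$ is accepted, and $[\min X_i,\alpha_i-1]$ is empty or not accepted\;
  find $\beta_i\in X_i$ such that $[\beta_i,\max X_i]$ is accepted, and $[\beta_i+1,\max X_i]$ is empty or not accepted\;
 }
 replace $X_i$ by $[\alpha_i,\beta_i]$ for all $0<i<q$\;
}
\caption{$\Query$}\label{alg:query}
\end{algorithm}

The interval $X_i$ itself is accepted. So $\alpha_i$ and $\beta_i$ can be found by binary search, maintaining one accepted interval and one that is empty or not accepted. No monotonicity of acceptance is needed.

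\subsection{Solving an Instance}

Algorithm~\ref{alg:solve} describes $\Solve$. Its merge step and main step are explained next.

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{An instance $\cI$, a precision $E$ and a budget $D$}
\lIf{$\cI$ consists of two leaves}{scan $X_1$ and \Return an optimal route with exact labels}
\lIf{$D=0$}{fail with the certificate $\nu\equiv1$}
\lIf{$r>h$}{\Return the result of the merge step}
\tcp{main step}
\For{$i=1$ \KwTo $r$}{
 $\Mark(i,\min X_i)$; $\Mark(i,\max X_i)$\;
}
\Return the guide of $v$ in column $r$\;
\caption{$\Solve$}\label{alg:solve}
\end{algorithm}

\subsubsection{The Merge Step}
Pair the slabs as $(S_1,S_2),(S_3,S_4),\dots$, leaving the last one alone if $r$ is odd. Turn each pair $(S_t,S_{t+1})$ into a composite slab with inner interval $X_t$. The resulting instance has the same optimum.

Call $\Solve$ on it with precision $\max\{1,E/2\}$ and budget $D+b$. Then expand each merged step of the returned route into two steps by calling $\Query$ with precision $E_2$ and budget $D+b$. If any call fails with certificate $\nu'$, fail with $k^{-b}\nu'$.

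\subsubsection{The Main Step}
Here $r\le h$ and $D\ge1$. Throughout this step, all calls to $\Query$ use precision $E_2$ and budget $D-1$. All direct calls to $\Solve$ use precision $E_1$ and budget $D-1$.

\paragraph{Marks, guides and cells.}
Each column $t\ge1$ holds a set of \emph{marks} in $X_t$, initially empty. A mark $z$ is stored with its own \emph{guide}, a labelled route from $u$ to $z$. Let $\pi(z)$ be the point of this guide in column $t-1$. We maintain that $\pi$ is nondecreasing on the marks of each column. Column $0$ has the trivial guide $(u)$. A guide \emph{reaches} column $j$ if it ends in column $j$ or later.

Two consecutive marks $z<z'$ of column $t$ form a \emph{cell} $Y=[z,z']$, with rectangle
\[
R(Y)=[\pi(z),\pi(z')]\times[z,z']\subseteq R_t.
\]
Four calls to $\Query$ estimate $\sigma_{S_t}(R(Y))$ to within $2\bar E_2$. We call $Y$ \emph{stiff} if the estimate is at least $E_1+2\bar E_2$, and \emph{flat} otherwise. This test is recomputed whenever it is needed. By integrality,
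\begin{equation}\label{eq:stiff}
Y\text{ stiff}\implies\sigma_{S_t}(R(Y))\ge E_1,\qquad
Y\text{ flat}\implies\sigma_{S_t}(R(Y))\le\bar E_1+4\bar E_2\le5\bar E_1.
\end{equation}

\paragraph{Corridors.}
Suppose we wish to mark a new point $z$ in column $i$. At this time both ends of each of $X_1,\dots,X_{i-1}$ are marked. Let $\cG$ be the set of guides ending in columns $0,\dots,i-1$. Let $z^-<z<z^+$ be the nearest marks in column $i$, and put
\[
A=\{x\in X_{i-1}:\pi(z^-)\le x\le\pi(z^+)\}.
\]
If $z^-$ or $z^+$ does not exist, the corresponding inequality is omitted.

Fix $1\le j<i$. A \emph{gap} in column $j$ is a maximal interval $G\subseteq X_j$ that avoids $P_j$ for every $P\in\cG$ reaching column $j+1$. Each such guide is \emph{lower} or \emph{upper}, according as $P_j<\min G$ or $P_j>\max G$.

The \emph{corridor} of $G$ is the following sequence $B_j,\dots,B_{i-1}$. Set $B_j=G$. For $j<t<i$, let $B_t$ consist of the points of $X_t$ that are strictly above all lower guides and strictly below all upper guides reaching column $t$. Finally, replace $B_{i-1}$ by $B_{i-1}\cap A$.

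Suppose all these sets are nonempty. For $j<t<i$, the interval $B_t$ contains no mark, so it lies in the interior of a cell $Y_t$. The guides of the two ends of $Y_t$ are a lower guide and an upper guide. Hence
\begin{equation}\label{eq:cell}
B_{t-1}\times B_t\subseteq R(Y_t)\qquad(j<t<i).
\end{equation}
A corridor is \emph{usable} if all its sets are nonempty and all these cells are stiff.

\paragraph{Candidates.}
We consider two kinds of labelled routes to $z$.
\begin{itemize}
\item \emph{Short candidates.} Take the guide of $z^-$ or of $z^+$, when it exists, or the trivial guide if $i=1$. Follow it up to column $i-1$ and then step to $z$. Obtain the last label from $\Query$.
\item \emph{Long candidates.} Take $1\le j<i$, a usable corridor $B_j,\dots,B_{i-1}$, and any $P\in\cG$ reaching column $j-1$. Form the instance with slabs $S_j,\dots,S_i$ and intervals
\[
\{P_{j-1}\},\ B_j,\ \dots,\ B_{i-1},\ \{z\}.
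\]
\emph{Open} its first and last slabs as described below, and call $\Solve$. Contract the steps through each opened slab into one step, adding their labels. Append the result to the part of $P$ up to column $j-1$.
\end{itemize}
Every candidate passes through $A$. Choosing any of them as the guide of $z$ therefore keeps $\pi$ nondecreasing.

Opening leaves a leaf unchanged. Suppose the first slab $S_j$ is composite, and put $p=P_{j-1}$. Use $\Query$ to find $S_j$-routes $P^-$ from $p$ to $\min B_j$ and $P^+$ from $p$ to $\max B_j$. Replace $S_j$ by its children, with the interval
\[
[\min\{P^-_s,P^+_s\},\ \max\{P^-_s,P^+_s\}]
\]
in its $s$th inner column. Open the last slab in the same way, using routes from the two ends of $B_{i-1}$ to $z$. The resulting instance has at most $r+2k$ slabs.

\paragraph{Marking a point.}
Algorithm~\ref{alg:mark} tries all candidates. To recover from failures, each column $t$ also keeps a list of \emph{witnesses}, initially empty. A witness is an interval that was once a stiff cell. Witnesses in the same column have disjoint interiors, and their endpoints stay marked, with unchanged guides. The only other marks are the ends of $X_t$ and the midpoints of the witnesses, rounded down.

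\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{A column $i$ and a point $z\in X_i$}
\While{$z$ is not marked in column $i$}{
 generate the candidates for $z$ one at a time, keeping one of least value\;
 \eIf{no call fails}{
  mark $z$, with this candidate as its guide\;
 }{
  abandon this attempt at the first failure, and apply (F1), (F2) or (F3)\;
 }
}
\caption{$\Mark$}\label{alg:mark}
\end{algorithm}

Let $\nu'$ be the certificate of the failed call.
\begin{enumerate}
\item[(F1)] If it was a call to $\Query$, the current $\Solve$ fails with $k\nu'$.
\end{enumerate}
Otherwise it was the call to $\Solve$ for a long candidate. By probing, find the first $t\in[j,i]$ such that
\begin{equation}\label{eq:blame}
\nu'(S_t)\ge k^{D-1}/h,\quad\text{and $S_t$ is composite if $t\in\{j,i\}$.}
\end{equation}
We show below that such a $t$ exists.
\begin{enumerate}
\item[(F2)] If $t\in\{j,i\}$, the current $\Solve$ fails with $4hk\,\nu'|_{S_t}$.
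\item[(F3)] If $j<t<i$, we \emph{blame} the cell $Y_t$. If it lies inside a witness, remove that witness. Add $Y_t$ as a witness, and associate $\nu'|_{S_t}$ with it. Discard all marks of column $t$ that are no longer an end of $X_t$, or an endpoint or midpoint of a witness.

If column $t$ now has $m$ witnesses, with associated functions $\nu_1,\dots,\nu_m$, the current $\Solve$ fails with $\frac1{2K_1}\sum_s\nu_s$. Otherwise, call $\Mark$ on column $t$ and the midpoint of $Y_t$.
\end{enumerate}
For each witness we store only the number $\nu_s(J)$, where $J$ is the probe of the current $\Solve$.

Since the endpoints of witnesses are marks, a blamed cell either lies inside a witness or is disjoint from the interiors of all of them. A call to $\Mark$ in column $t$ blames only cells in earlier columns. So the midpoint of a new witness is marked before any further cell of its column is blamed.

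\subsection{Correctness}

\begin{lemma}\label{lem:correct}
Both procedures terminate and satisfy the following.
\begin{enumerate}
\item $\Solve(\cI,E,D)$ either returns a labelled route from $u$ to $v$ with error at most $\bar E$, or fails with a $D$-certificate $\nu$ such that
\[
\nu(c)\le\lambda_c(S_t,R_t,E)\qquad\text{for every $t$ and every layer $c$ of $S_t$.}
\]
\item $\Query(S,x,y,E,D)$ either returns a labelled $S$-route from $x$ to $y$ with value at most $d_S(x,y)+\bar E$, or fails with a $D$-certificate $\nu$ such that
\[
\Gamma\nu(c)\le\lambda_c(S,\{(x,y)\},E)\qquad\text{for every layer $c$ of $S$.}
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:correct}]
Give a call to $\Solve$ with $r$ slabs and budget $D$ the \emph{rank} $D+r/(4k)$. Ranks are positive.

\begin{claim}\label{cl:rank}
When $\Solve$ calls $\Solve$, directly or through $\Query$, the rank decreases by at least $1/2$.
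\end{claim}
\begin{proof}
In the main step, the budget falls by $1$ and the number of slabs rises by at most $2k$. In the merge step, the budget rises by $b$ and the number of slabs falls by at least $(r-1)/2\ge8bk$.
\end{proof}

We use induction on the rank. We may thus assume part 1 for all calls to $\Solve$ made by the call under consideration. We first show that this implies part 2 for $\Query$, and then prove part 1.

\medskip\noindent\emph{The procedure $\Query$.}
The leaf case is trivial. For a composite slab, let $R=\{(x,y)\}$. We show that at the start of round $e$, the instance $\cI$ contains every optimal $S$-route from $x$ to $y$, and $X_i\subseteq H_i(R,e)$ for all $i$. This holds for $e=\Delta$, since all $S$-routes cost at most $\Delta$.

In round $e$ we then have $d_S(x,y)\le\val(P)\le d_S(x,y)+\bar e$. Any tested interval containing the $i$th point of an optimal route is accepted. Thus all optimal routes pass through $[\alpha_i,\beta_i]$. Conversely, an accepted interval contains the $i$th point of a route with excess at most $2\bar e\le4(e/2)$. Thus $H_i(R,e/2)$ contains a point at most $\alpha_i$ and a point at least $\beta_i$. This proves the invariant, and hence the bound on the returned value.

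If a call fails in round $e\ge E$, its rectangle in each child $S'$ lies inside $R^e$. Its certificate therefore satisfies
\[
\Gamma\nu(c)\le\Gamma\lambda_c(S',R^e,e)\le\lambda_c(S,R,E),
\]
by Lemma~\ref{lem:load}(d).

\medskip\noindent\emph{The base cases of $\Solve$.}
An instance of two leaves is solved exactly. Every other instance has at least three layers, and all loads are at least $1$. So $\nu\equiv1$ is a valid $0$-certificate.

\medskip\noindent\emph{The merge step.}
There are at most $h$ merged slabs. On success the error is at most $\bar E/2+h\bar E_2\le\bar E$.

Let $S$ be a merged slab, with rectangle $R$ in the merged instance. For its child $S_t$ we have $R^*=R_t$. If the call to $\Solve$ fails, Lemmas~\ref{lem:load}(a) and~\ref{lem:key} give
\[
\nu'(c)\le2\lambda_c(S,R,E)\le82\Lambda\Gamma\lambda_c(S_t,R_t,E)
\]
for each layer $c$ of $S_t$. An unpaired slab satisfies the same final bound by Lemma~\ref{lem:load}(a) alone. If a call to $\Query$ fails, then
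\[
\Gamma\nu'(c)\le K_2\lambda_c(S,R,E)\le41\Lambda\Gamma K_2\lambda_c(S_t,R_t,E).
\]
Since $K_2\le\Gamma$, in both cases \eqref{eq:b} shows that $k^{-b}\nu'$ is bounded by the required loads. Its sum is at least $3k^D$.

\medskip\noindent\emph{The main step.}
We establish four claims about the construction of guides, and then check the failure rules.

\begin{claim}\label{cl:count}
In each column, fewer than $m\Lambda$ cells are blamed and at most $m\Lambda$ guides are created.
\end{claim}
\begin{proof}
A blamed cell $[z,z']$ has an interior point, so its length $z'-z$ is at least $2$. A cell inside a witness is one of its two halves. Thus a witness and its successive replacements comprise at most $\lceil\log w\rceil\le\Lambda-1$ blamed cells. There are at most $m$ such sequences, because the number of witnesses never decreases. Apart from the two ends of $X_t$, each new guide is caused by a blamed cell.
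\end{proof}

\begin{claim}\label{cl:open}
Opening a composite slab $S_t$ increases the optimum of the instance by at most $2\bar E_2$. The rectangle given to each child lies in the hull $R_t^{E_1}$ in that child.
\end{claim}
\begin{proof}
We treat the first slab; the last is symmetric. The routes $P^-$ and $P^+$ have endpoint pairs in $R_j$ and excess at most $\bar E_2\le4E_1$. This proves the second statement.

Let $Q$ be an optimal $S_j$-route from $p$ to some $y\in B_j$. The route $Q\wedge P^-$ ends at $\min B_j$, so it costs at least $\cost(P^-)-\bar E_2$. By Lemma~\ref{lem:monge}(3), the route $Q\vee P^-$ from $p$ to $y$ costs at most $\cost(Q)+\bar E_2$. Likewise $(Q\vee P^-)\wedge P^+$ runs from $p$ to $y$ and costs at most $\cost(Q)+2\bar E_2$. It lies in the new intervals.
\end{proof}

The new intervals lie in the intervals $Z_s$ of the opened slab. Hence contracting its steps gives a valid label, and all candidates are labelled routes of $\cI$.

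\begin{claim}\label{cl:splice}
Let $Q$ be an optimal route from $u$ to the point $z$ of column $i$. Let $P$ be a guide with error at most $\eta$ that reaches column $j$, where $1\le j\le i$. Write $P_{<j}$ for its part up to column $j-1$. Then
\[
\val(P_{<j})+d_j(P_{j-1},Q_j)+\sum_{t=j+1}^id_t(Q_{t-1},Q_t)\le F_i(z)+\eta+\sw_j(P,Q).
\]
\end{claim}
\begin{proof}
The part of $P$ up to column $j$ also has error at most $\eta$. Otherwise, replacing it by an optimal route would lower the value of $P$ by more than $\eta$. Therefore
\[
\val(P_{<j})+d_j(P_{j-1},P_j)\le F_j(P_j)+\eta\le F_{j-1}(Q_{j-1})+d_j(Q_{j-1},P_j)+\eta.
\]
By the definition of $\sw_j$, this rearranges to
\[
\val(P_{<j})+d_j(P_{j-1},Q_j)\le F_{j-1}(Q_{j-1})+d_j(Q_{j-1},Q_j)+\eta+\sw_j(P,Q).
\]
Add the remaining steps of $Q$ to both sides.
\end{proof}

Put $\eta_i=i(10\bar E_1+m\Lambda\bar E_2)$.

\begin{claim}\label{cl:error}
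An attempt in which no call fails finds a candidate. The $a$th guide created in column $i$ has error at most $\eta_{i-1}+10\bar E_1+a\bar E_2$, which is at most $\eta_i$.
\end{claim}
\begin{proof}
The last inequality follows from Claim~\ref{cl:count}. We use induction on the order in which guides are created. If $i=1$, the short candidate from the trivial guide has error at most $\bar E_2$. So let $i\ge2$, and let $Q$ be an optimal route to the new mark $z$.

Suppose first that $Q_{i-1}\notin A$. Say $Q_{i-1}<\pi(z^-)$; the other case is symmetric. Let $P$ be the guide of $z^-$. Since $Q_i>P_i$, we have $\sw_i(P,Q)\le0$. By Claim~\ref{cl:splice}, the error of the short candidate from $P$ exceeds that of $P$ by at most $\bar E_2$. This gives the required bound.

Now suppose $Q_{i-1}\in A$. Call $t\in[1,i-1]$ a \emph{restart step} if some $P\in\cG$ reaches column $t$ and has $\sw_t(P,Q)\le5\bar E_1$. Step $1$ is a restart step, because column $1$ has a guide and $P_0=Q_0$ implies $\sw_1(P,Q)=0$. Let $j$ be the last restart step.

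Fix $t$ with $j<t<i$. Every $P\in\cG$ reaching column $t$ has $\sw_t(P,Q)>0$. By Lemma~\ref{lem:monge}(2), $Q$ is strictly on the same side of $P$ in columns $t-1$ and $t$. In particular, $Q_t$ is interior to a cell $Y$, and $(Q_{t-1},Q_t)\in R(Y)$. If $P$ is the guide of the lower end of $Y$, then
\[
\sigma_{S_t}(R(Y))\ge\sw_t(P,Q)>5\bar E_1.
\]
So $Y$ is stiff by \eqref{eq:stiff}.

It follows that $Q_j$ lies in a gap of column $j$. (If $j=i-1$, all of $X_j$ is a gap.) The corridor of this gap contains $Q_j,\dots,Q_{i-1}$ and is usable. Consider the long candidate formed from this corridor and a guide $P$ that makes $j$ a restart step. Before opening, its instance contains the route $(P_{j-1},Q_j,\dots,Q_i)$. By Claims~\ref{cl:splice} and~\ref{cl:open}, and the guarantee for the recursive call, the candidate has error at most
\[
\eta_{i-1}+5\bar E_1+4\bar E_2+\bar E_1\le\eta_{i-1}+10\bar E_1.\qedhere
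\]
\end{proof}

Every attempt marks a point, blames a cell, or makes the current $\Solve$ fail. So Claim~\ref{cl:count} gives termination. On success, Claim~\ref{cl:error} and \eqref{eq:prec} bound the error by
\[
\eta_h=10h\bar E_1+hm\Lambda\bar E_2\le\tfrac{10}{32}\bar E+\tfrac12\bar E\le\bar E.
\]

It remains to check the failure rules. In (F1), the failed query concerns a pair in some $R_t$. Hence
\[
\Gamma\nu'(c)\le\lambda_c(S_t,R_t,E_2)\le K_2\lambda_c(S_t,R_t,E).
\]
Since $\Gamma=kK_2$, the function $k\nu'$ is a valid $D$-certificate.

Now suppose the call for a long candidate fails. If $S_j$ or $S_i$ is a leaf, its rectangle in that call has a side consisting of one point. It therefore has stiffness $0$ and load $1$. Such leaves carry at most $2$ of the total of $\nu'$. The remaining slabs, of which there are at most $h$, carry at least $3k^{D-1}-2\ge k^{D-1}$. So an index satisfying \eqref{eq:blame} exists.

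In (F2), the slab $S_t$ was opened. For a layer $c$ in its child $S'$, Claim~\ref{cl:open} and Lemma~\ref{lem:load}(d) give
\[
\Gamma\nu'(c)\le\Gamma\lambda_c(S',R_t^{E_1},E_1)\le K_1\lambda_c(S_t,R_t,E).
\]
Since $\Gamma\ge4hkK_1$, the function $4hk\,\nu'|_{S_t}$ is bounded by the required loads. By \eqref{eq:blame}, its sum is at least $4k^D$.

In (F3), let $W_1,\dots,W_m$ be the witnesses of column $t$ in increasing order. Their endpoints have kept their guides, and $\pi$ is nondecreasing. Thus the rectangles $R(W_s)$, as they were when blamed, form a staircase inside $R_t$. Each has stiffness at least $E_1$ by \eqref{eq:stiff}. By \eqref{eq:cell}, we have $\nu_s(c)\le\lambda_c(S_t,R(W_s),E_1)$. Lemma~\ref{lem:load}(c) gives
\[
\sum_s\nu_s(c)\le2K_1\lambda_c(S_t,R_t,E).
\]
The certificate $\frac1{2K_1}\sum_s\nu_s$ is therefore bounded by the required loads. Its sum is at least $mk^{D-1}/(2K_1h)=4k^D$. This completes the induction.
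\end{proof}

\subsection{Time and Space}

Let $S_0$ be the slab on all $\ell$ layers obtained by repeatedly dividing an interval of $s\ge2$ layers into $\min\{k,s\}$ nearly equal parts. All its inner intervals, at every level, are $[w]$. Then $d_{S_0}$ is the min-plus product of $M_1,\dots,M_\ell$, and the tree of $S_0$ has height at most $L=\lceil\log_kN\rceil$. Put
\[
D_0=(b+2)L+1=O\!\left(\frac{\log N}{\eps^2\log\log N}\right).
\]

\begin{lemma}\label{lem:resources}
The call $\Query(S_0,x,y,1,D_0)$ uses $O(\log^{2+\eps}N)$ bits of space and $N^{O(1/\eps^2)}$ time.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:resources}]
By Claim~\ref{cl:rank}, calls to $\Solve$ are nested to depth $O(D_0)$.

Consider one main step. By Claim~\ref{cl:count} it makes $O(hm\Lambda)$ attempts. At any time it stores $O(hm)$ guides, since a column has at most $3m+2$ marks. An attempt therefore examines $O(h(hm)^2)$ candidates. Each candidate requires $O(h)$ calls to $\Query$ and at most one direct call to $\Solve$. Handling a failure requires $O(h)$ repetitions with different probes. A merge step makes $O(h)$ calls, and each $\Query$ makes $O(k\Lambda^2)$ calls to $\Solve$.

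Thus each $\Solve$ has $O(\log^CN)$ recursive children, for an absolute constant $C$. Its other work takes polynomial time. The total time is $(\log N)^{O(D_0)}N^{O(1)}=N^{O(1/\eps^2)}$.

Points, precisions, budgets and labels fit in $O(\log N)$ bits. So do the probed sums of certificates. They are dyadic rationals, and a common denominator and a bound on the numerator grow by only a polylogarithmic factor at each level of recursion.

A slab in the tree of $S_0$ is represented by its interval of layers. A merged slab is represented by a pointer to a record of $O(1)$ words, stored by the call that created it. That call remains on the stack as long as the slab is in use.

A frame of $\Query$ needs $O(k)$ words. A frame of $\Solve$ needs $O(h^2m)=O(k^5)$ words for its guides. This also covers its witnesses, its current candidate and its at most $h$ suspended calls to $\Mark$. The total space is $O(D_0k^5\log N)=O(\log^{2+\eps}N)$ bits.
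\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monge}]
Run $\Query(S_0,x,y,1,D_0)$. By Lemmas~\ref{lem:correct} and~\ref{lem:resources}, it suffices to show that this call cannot fail.

A leaf has stiffness at most $2N$, and hence load at most $3N$. Apply Lemma~\ref{lem:key} along the path from $S_0$ to the leaf of a layer $c$. By \eqref{eq:b},
\[
\lambda_c(S_0,\{(x,y)\},1)\le(41\Lambda\Gamma)^L\cdot3N\le3Nk^{bL}.
\]
A certificate of failure would therefore have sum at most $3N^2k^{bL}\le3k^{(b+2)L}<3k^{D_0}$. This contradicts the definition of a $D_0$-certificate. So the call succeeds, and at precision $1$ its value is exactly $d_{S_0}(x,y)$.
\end{proof}

\section{Edit Distance, LCS and LIS}\label{sec:strings}

\subsection{Reducing Grids to Monge Products}

An \emph{alignment grid} has vertices $(i,a)$ for $0\le i\le n_1$ and $0\le a\le n_2$, where $n_1,n_2\le n$. From $(i,a)$ there is a horizontal edge to $(i+1,a)$, a vertical edge to $(i,a+1)$ and a diagonal edge to $(i+1,a+1)$, whenever that vertex exists.

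\begin{lemma}\label{lem:grid}
Suppose the edge weights of an alignment grid are integers in $[0,C]$, where $C=n^{O(1)}$, and are computable in $O(\log n)$ space. Then the distance from $(0,0)$ to $(n_1,n_2)$ can be computed, and a shortest path output in order, with $O(\log^{2+\eps}n)$ bits of space in $n^{O(1/\eps^2)}$ time.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
Let $\Omega=2nC+1$, which exceeds the weight of every path. We define matrices indexed by $\{0,\dots,n_2\}$. Let $V_i(a,a')$ be the weight of the vertical path from $(i,a)$ to $(i,a')$ if $a\le a'$, and let it be $\Omega(a-a')$ otherwise. Let
\[
U_i(a,a')=\Omega(a'-a)(a'-a-1)+\omega_i(a,a'),
\]
where $\omega_i(a,a')$ is the weight of the edge from $(i-1,a)$ to $(i,a')$ if $a'-a\in\{0,1\}$, and is $0$ otherwise.

Stiffness is additive over unit squares, so it suffices to check the Monge inequality on $[a,a+1]\times[a',a'+1]$. In $V_i$, this square has stiffness $0$ if $a\ne a'$, and at least $\Omega$ if $a=a'$. In $U_i$, the quadratic term contributes $2\Omega$ and $\omega_i$ contributes at least $-2C$. Thus all these matrices are Monge. Their entries are nonnegative, polynomially bounded and computable in logarithmic space.

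Consider the sequence $V_0,U_1,V_1,\dots,U_{n_1},V_{n_1}$. Its routes from $0$ to $n_2$ of cost less than $\Omega$ correspond exactly to the paths of the grid, with the same costs. Theorem~\ref{thm:monge} therefore computes the distance.

To output a path, build an optimal route from left to right. Given the current point, try each possible next point, and apply Theorem~\ref{thm:monge} to the remaining matrices to find its distance to the end. Choose a point minimizing this distance plus the cost of the next step, and output the corresponding edges. This takes $O(n^2)$ applications of the theorem, all in the same space.
\end{proof}

\subsection{Output the Alignment or Subsequence}

\begin{proof}[Proof of Theorem~\ref{thm:ed}]
Take $n_1=|x|$ and $n_2=|y|$. Give horizontal and vertical edges weight $1$. Give the diagonal edge into $(i,a)$ weight $0$ if $x_i=y_a$, and weight $1$ otherwise. Paths are alignments, and the distance is $\ed(x,y)$. Apply Lemma~\ref{lem:grid}.
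\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lcs}]
Use the same grid, but give mismatching diagonal edges weight $2$. A path with $s$ matching diagonal edges has weight $|x|+|y|-2s$. The matching edges of a shortest path therefore spell a longest common subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lis}]
Let $\rho_i=1+|\{j:x_j<x_i\}|$, which is computable in logarithmic space. Then $x_i<x_j$ if and only if $\rho_i<\rho_j$. So increasing subsequences of $x$ correspond to common subsequences of $\rho_1\cdots\rho_n$ and $1\,2\cdots n$. Apply the algorithm of Theorem~\ref{thm:lcs}, and output $x_i$ for each matched position $i$.
\end{proof}

\subsection{Further Consequences}

\begin{corollary}
For every constant $\eps>0$, the following problems can be solved deterministically in polynomial time with $O(\log^{2+\eps}n)$ bits of space:
\begin{enumerate}
\item weighted edit distance (minimum alignment cost) and dynamic time warping, when the costs are nonnegative, polynomially bounded integers computable in logarithmic space;
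\item discrete Fr\'echet distance, when distances between points can be compared in logarithmic space;
\item reachability in layered grid graphs, and in layered planar digraphs.
\end{enumerate}
\end{corollary}

\begin{proof}
The problems in the first item are shortest path problems in alignment grids. For dynamic time warping, move the cost of each vertex to its incoming edges and add the cost of the initial vertex.

Reachability in a subgraph of an alignment grid reduces to Lemma~\ref{lem:grid} by giving present edges weight $0$ and absent edges weight $1$. This covers layered grid graphs, whose edges all point north or east. It also covers discrete Fr\'echet distance: try the distance of each pair of points as the threshold, and retain a pair giving the least feasible one.

Finally, reachability in layered planar digraphs is logspace reducible to reachability in layered grid graphs (\cite{ABC09}; see also \cite{CT17}). Our time and space bounds are preserved under logspace reductions.
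\end{proof}

\section{Discussion and Open Problems}\label{sec:open}

Exact ED, LCS and LIS can be computed in polynomial time with nearly the space of Savitch's algorithm. In particular, none of them is $\mathsf{NL}$-hard under logspace reductions unless $\mathsf{NL}\subseteq\mathsf{SC}$. We have not settled the following questions.

\begin{enumerate}
\item Can the space be reduced to $O(\log^2n)$, or even to $O(\log n)$, in polynomial time? Each level of our recursion spends a polylogarithmic factor on binary searches and changes of precision. We compensate by taking $k=\log^{\Omega(1)}n$, which is the source of the extra $\log^\eps n$.
\item How small can the running time be? It would be interesting to compute edit distance exactly in $n^{2+o(1)}$ time with strongly sublinear space.
\item Is reachability in all planar digraphs in $\mathsf{SC}$? Our argument uses the fact that every route crosses the layers in the same order.
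\end{enumerate}

\appendix
\section{Proofs of Results in Section~\ref{sec:prelim}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:monge}]
By telescoping, the stiffness of a rectangle is the sum of the stiffnesses of the unit squares $[x,x+1]\times[y,y+1]$ that it contains. These are nonnegative, and distinct members of a staircase share no unit square. This proves part 1.

For part 2, consider the rectangle with corners $(P_{j-1},P_j)$ and $(Q_{j-1},Q_j)$. By the definitions, $\sw_j(P,Q)$ equals its stiffness if $(P_{j-1}-Q_{j-1})(P_j-Q_j)>0$, and equals the negative of its stiffness otherwise.

For part 3, compare the costs step by step. If $(P_{j-1}-Q_{j-1})(P_j-Q_j)\ge0$, then $P\wedge Q$ and $P\vee Q$ use the same two entries of $d_j$ as $P$ and $Q$. Otherwise their total cost at step $j$ differs from that of $P$ and $Q$ by $\sw_j(P,Q)\le0$.

For part 4, let $x\le x'$ and $y\le y'$. Take optimal constrained routes $P$ from $x$ to $y'$ and $Q$ from $x'$ to $y$. Then $P\wedge Q$ and $P\vee Q$ are constrained routes from $x$ to $y$ and from $x'$ to $y'$. Part 3 gives the Monge inequality.
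\end{proof}

\end{document}
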